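\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{expl}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Renormalised velocity and density of states of two-dimensional massless Dirac operators with random scalar potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
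A weak random scalar potential is a marginal perturbation of the massless Dirac operator of graphene. The renormalisation group predicts that a potential of strength $g$ slows the electrons logarithmically and fills in the Dirac point at the energy scale $e^{-\pi/g^2}$. We prove both predictions, with their constants, for Gaussian potentials of finite range. On a torus of side $e^{\pi\beta/g^2}$, $\beta<1$, the low-lying eigenvalues are asymptotically those of the free operator with velocity $\sqrt{1-\beta}$. In the whole plane, the density of states at the Dirac point is positive and equals $\exp\{-(\pi+o(1))/g^2\}$. The proof uses no perturbation series. It rests on the geometry of zero energy solutions and on Gaussian isoperimetry.
\end{abstract}

\section{Introduction}

The subject of this paper is the operator
\begin{equation}\label{eq:H}
H=D+q(x),\qquad D=-i\Big(\sigma_1\frac{\partial}{\partial x_1}+\sigma_2\frac{\partial}{\partial x_2}\Big)
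\quad\mbox{in } L^2(\R^2;\mathbb C^2),
\end{equation}
with the Pauli matrices
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\]
and the random potential
\begin{equation}\label{eq:q}
q=g\,u*W .
\end{equation}
Here $W$ is real white noise, $g>0$, and $u\in C_0^\infty(\R^2)$ is radial, non-negative, supported in the unit disc and of integral $1$. Thus $q$ is a smooth stationary Gaussian field whose covariance has integral $g^2$, and $H$ is essentially self-adjoint on $C_0^\infty$ \cite[Theorem 4.3]{Th}. The density of states measure is
\[
\nu_g(I)=\E\,\tr\,1_I(H)(0,0),
\]
where $1_I(H)(x,y)$ is the kernel of the spectral projection. For $g=0$ it is $|\lambda|\,d\lambda/2\pi$, and the density vanishes at the Dirac point $\lambda=0$. We write $H_L$ for the operator (\ref{eq:H}) on the torus $\T=\R^2/L\mathbb Z^2$, with $W$ replaced by white noise on $\T$.

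We have two aims, both concerning the limit $g\to0$. The first is to show that the Dirac cone survives on all length scales $L=e^{\pi\beta/g^2}$ with $\beta<1$, with the reduced velocity
\begin{equation}\label{eq:v}
v(L)=\Big(1-\frac{g^2}{\pi}\log L\Big)^{1/2};
\end{equation}
see Theorem \ref{th:velocity}. The second is to show that the cone is destroyed where this velocity vanishes. According to Theorem \ref{th:dos}, the measure $\nu_g$ has a density on the interval $|\lambda|\le e^{-\pi/g^2}$, and there
\begin{equation}\label{eq:dos}
\frac{d\nu_g}{d\lambda}=\exp\Big(-\frac{\pi+o(1)}{g^2}\Big).
\end{equation}
Neither formula depends on the profile $u$.

Schmidt and Umeda \cite{SU}, motivated by disordered graphene, asked what a scalar potential can do to the spectrum of $D$. They proved that the spectrum is $\R$ if the potential is nearly constant on a sequence of large discs. This applies almost surely to (\ref{eq:q}), but it does not say how many states the disorder puts at the Dirac point. In physics that question goes back to Fradkin \cite{Fr}. The self-consistent Born approximation gives the energy scale $e^{-2\pi/g^2}$ \cite{SA}. The one-loop renormalisation group \cite{LFSG,AE,OGM} finds that the disorder is marginally relevant, and leads to (\ref{eq:v}) and (\ref{eq:dos}). These are formal calculations. We know of no earlier proof of (\ref{eq:v}), nor of an upper bound $e^{-c/g^2}$ in (\ref{eq:dos}) with any $c>0$.

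In three dimensions weak disorder is irrelevant, and the states at the Dirac point come from rare regions; see \cite{NHS,Wi}, and \cite{AFP} for a rigorous treatment of a hierarchical model. In two dimensions each of the roughly $g^{-2}$ dyadic scales contributes equally. Our results are therefore closer to those on two-dimensional directed polymers \cite{BL,CSZ} and on diffusion in the curl of the Gaussian free field \cite{CMOW,ABK}. Unlike those models, $H$ has neither positivity nor coercivity. Moreover, a typical sample of side $e^{\pi\beta/g^2}$ contains regions in which the potential is not perturbative at all.

We work with a low-lying eigenfunction, which defines a conformally parametrised surface in $\R^3$ with Willmore energy given by the square of the potential \cite{Fri}. Section 2 uses this to prove a Liouville theorem for potentials of energy below $4\pi$. Section 3 deduces a regularity theorem by compactness, in the manner of Avellaneda and Lin \cite{AL} and Simon \cite{Si}. In Section 4 this bounds the sensitivity of the eigenfunction to the noise, as in stochastic homogenisation \cite{GO}. Formula (\ref{eq:v}) then comes from Parseval's identity. Section 5 proves (\ref{eq:dos}) by spectral averaging \cite{CH}. Lower bounds on the density of states by averaging are due to Wegner \cite{We} and, for continuum Schr\"odinger operators, to Gebert \cite{Ge}.

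\section{Zero energy solutions for square-integrable potentials}

The real span $\mathbb H$ of $I$ and $e_j=-i\sigma_j$, $j=1,2,3$, is the algebra of quaternions. We identify a spinor with the quaternion whose first column it is, and imaginary quaternions with vectors in $\R^3$. Then $D=e_1\partial_1+e_2\partial_2$, and $H$ commutes with right multiplication by constants. We write $\av{f}_B$ for the mean of $f$ over a disc $B$, $\|f\|_{p,B}=\av{|f|^p}_B^{1/p}$, and $B_R=B(0,R)$.

If $\Psi$ is $\mathbb H$-valued and $(D+q)\Psi=E\Psi$, we introduce its density and current,
\[
\mu=|\Psi|^2,\qquad A_j=\bar\Psi e_j\Psi\in\R^3\quad(j=1,2).
\]
The vectors $A_1,A_2$ are orthogonal and of length $\mu$. Put $\curl A=\partial_1A_2-\partial_2A_1$. Using $e_2\partial_1-e_1\partial_2=e_3D$, one finds
\begin{equation}\label{eq:id}
\dv A=0,\qquad \curl A=2(E-q)\bar\Psi e_3\Psi,\qquad
\bar\Psi(H-E)(\Psi w)=\dv(Aw).
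\end{equation}

We shall need two results from geometry.

\begin{lem}[\textbf{B\"ar \cite{Ba}}]\label{lem:bar}
Every eigenvalue $\lambda$ of the Dirac operator of a Riemannian metric on the two-sphere satisfies $\lambda^2\,{\rm area}\ge4\pi$. Consequently, for $h\in L^2(\R^2)$,
\begin{equation}\label{eq:bar}
\big\|\,|h|^{1/2}D^{-1}|h|^{1/2}\big\|\le(4\pi)^{-1/2}\|h\|_{L^2}.
\end{equation}
\end{lem}

Indeed, if $h^2|dx|^2$ extends to a smooth metric on the sphere, the operator in (\ref{eq:bar}) is the inverse of its Dirac operator, by conformal covariance. The general case follows by density, as $D^{-1}:L^{4/3}\to L^4$ is bounded.

\begin{lem}[\textbf{M\"uller and \v Sver\'ak \cite{MS}, Kuwert and Sch\"atzle \cite[Theorem 6.1]{KS}}]\label{lem:ms}
Let a complete conformal immersion of $\R^2$ in $\R^3$ have metric $e^{2\omega}|dx|^2$, square-integrable second fundamental form $I\!I$ and Gauss curvature $K$. If $\int K=0$ and $\int|K|\le8\pi-\delta$, then $\sup\omega-\inf\omega\le C(\delta)\int|I\!I|^2$. The integrals are with respect to area.
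\end{lem}

\begin{thm}\label{th:liouville}
Let $0<\beta<1$. There is $\Lambda_0\ge1$ such that the following holds for every real $h$ with $\|h\|_{L^2(\R^2)}^2\le4\pi\beta$.
\begin{itemize}
\item[\rm(i)] The equation $(D+h)\Phi=0$ has a solution with $1\le|\Phi|\le\Lambda_0$ a.e.
\item[\rm(ii)] Every solution $\psi\in L^4_{loc}$ with $\|\psi\|_{4,B_R}=O(R^{1/4})$ as $R\to\infty$ equals $\Phi c$ for a constant $c\in\mathbb H$.
\end{itemize}
\end{thm}

\noindent{\bf Proof.}
{\it Step 1. A solution with $\psi/|x-x_0|\in L^4(\R^2)$ vanishes.}
We use a device from the Pl\"ucker inequality of \cite{FLPP}. Let $z$ be the complex coordinate centred at $x_0$, let $\psi_1,\psi_2$ be the spinor components, and put $\tilde\psi=(\psi_1/z,\psi_2/\bar z)\in L^4$. As $D\psi=-2i(\partial_z\psi_2,\partial_{\bar z}\psi_1)$, we have $|D\tilde\psi|=|h||\tilde\psi|$ away from $x_0$. The singularity is removable, since no non-zero element of $W^{-1,4}_{loc}$ is supported in a point. Write $D\tilde\psi=|h|^{1/2}\phi$ with $|\phi|=|h|^{1/2}|\tilde\psi|\in L^2$. Then (\ref{eq:bar}) gives $\|\phi\|\le\sqrt\beta\|\phi\|$, so $\tilde\psi=0$.

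\smallskip\noindent
{\it Step 2. Proof of (i).}
Let first $h\in C_0^\infty$. By (\ref{eq:bar}), the equation $\Phi=1-D^{-1}(h\Phi)$ can be solved by iteration. The solution is smooth, $\Phi=1+O(|x|^{-1})$ and $\nabla\Phi=O(|x|^{-2})$. It has no zeros, by Step 1.

By (\ref{eq:id}), the form $A_2\,dx_1-A_1\,dx_2$ is the differential of a complete conformal immersion with metric $\mu^2|dx|^2$ and mean curvature of modulus $|h|/\mu$. Its total curvature is $-\int\Delta\log\mu\,dx=0$. Since $K$ is at most the square of the mean curvature,
\[
\int|K|=2\int K_+\le2\|h\|^2_{L^2}\le8\pi\beta,\qquad \int|I\!I|^2=4\|h\|^2_{L^2}.
\]
Lemma \ref{lem:ms} gives (i) after a normalisation. For general $h$ we approximate in $L^2$. The solutions are bounded in $W^{1,2}_{loc}$ by the equation, so a subsequence converges a.e.

\smallskip\noindent
{\it Step 3. Proof of (ii).}
Both $\psi$ and $\Phi$ lie in $W^{1,4/3}_{loc}$, so they are differentiable in the $L^4$ sense at almost every point \cite[Section 6.1]{EG}. Let $x_0$ be such a point and $c=\Phi(x_0)^{-1}\psi(x_0)$. Then $\|\psi-\Phi c\|_{4,B(x_0,r)}$ is $O(r)$ as $r\to0$ and $O(r^{1/4})$ as $r\to\infty$. Hence Step 1 applies to $\psi-\Phi c$. $\blacksquare$

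\begin{expl}
The potential $h=-2/(1+|x|^2)$ of \cite[Example 2.2]{SU} has $\|h\|_{L^2}^2=4\pi$ and a zero resonance $(1+|x|^2)^{-1}(I+i\sigma\cdot x)$, which tends to zero at infinity. Hence Theorem \ref{th:liouville} fails for $\beta=1$.
\end{expl}

Let $\K$ be the set of currents $(\bar\Phi e_1\Phi,\bar\Phi e_2\Phi)$, where $(D+h)\Phi=0$ for some real $h$ with $\|h\|^2_{L^2}\le4\pi\beta$, and
\[
(1-\beta)^{1/4}\Lambda_0^{-1}\le|\Phi|\le\Lambda_0\quad\mbox{a.e.}
\]
These $\Phi$ are bounded in $W^{1,2}_{loc}$, so $\K$ is compact in $L^2_{loc}$. It does not contain $0$. It is invariant under motions and dilations of the plane, under rotations of $\R^3$ and under $A\mapsto-A$.

\begin{lem}\label{lem:K}
If $A\in\K$, $w\in L^4_{loc}$, $\dv(Aw)=0$ and $\|w\|_{4,B_R}=O(R^{1/4})$, then $w$ is constant.
\end{lem}

\noindent{\bf Proof.}
Test the equation with $\Phi^{-1}\phi\in W^{1,2}$, where $\phi\in C_0^\infty$. This shows that $(D+h)(\Phi w)=0$. Now apply Theorem \ref{th:liouville}(ii) to $\Phi w$ and to $\Phi$. $\blacksquare$

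\section{A regularity theorem on the torus}

From now on we fix $\beta\in(0,1)$ and an exponent $m\ge100$. Constants $C,c$ may depend on $\beta$, $m$, $u$ and fixed test functions, but not on $g$, $L$ or the disc under consideration. In this section $q$ is any smooth real function on $\T$, and $L\ge10$. Functions on $\T$ are extended periodically.

A {\it corrector} is a pair $(\Psi,E)$ with $H_L\Psi=E\Psi$ and $\Psi$ nowhere zero. By (\ref{eq:id}), the substitution $\psi=\Psi w$ turns $H_L-E$ into the operator
\[
\cL w=\mu^{-1}\dv(Aw)\quad\mbox{in } L^2(\T,\mu\,dx).
\]
For $B=B(x,r)$ let $\Psi^B(y)=\Psi(x+ry)/\av\mu_B^{1/2}$, and let $\mu^B$, $A^B$ be its density and current. Suprema over $B$ refer to all discs of radius at most $L$. Put
\[
\Lambda(\Psi)=\sup_B\|\Psi\|_{m,B}\|\Psi^{-1}\|_{m,B},\qquad\Lambda=8\Lambda_0 .
\]
If $\Lambda(\Psi)\le\Lambda$, a comparison of concentric discs gives
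\begin{equation}\label{eq:weight}
\|(\Psi^B)^{\pm1}\|_{m,B_R}\le CR^{2/m}\qquad(R\ge1).
\end{equation}
Moreover, $|\Psi|^{\pm m}$ are then Muckenhoupt weights, so they satisfy a reverse H\"older inequality with uniform constants \cite[Chapter V]{St}.

Choose increasing finite sets $\mathcal D_N$ of real test functions, invariant under rotation by $\pi/2$, whose union is dense in $C_0^\infty(\R^2)$. Let
\[
d_N(A)=\min_{A'\in\K}\ \max_{j,\ \varphi\in\mathcal D_N}\Big|\int(A_j-A_j')\varphi\Big|.
\]
Finally, for a periodic function $f$ we define
\[
\omega_f(x,r)=\int_r^\infty\Big(\frac rs\Big)^{1/4}\min(s,L)\,\|f\|_{3/2,B(x,s)}\,\frac{ds}s .
\]
For $r\le L$ and $R\ge1$,
\begin{equation}\label{eq:omega}
c\,r\|f\|_{3/2,B(x,r)}\le\omega_f(x,r)\le C\|f\|_{L^2(\T)},\qquad
\omega_f(x,Rr)\le R^{1/4}\omega_f(x,r).
\end{equation}

\begin{thm}\label{th:reg}
There are $N$ and $C$ with the following property. Suppose that a corrector satisfies $\Lambda(\Psi)\le\Lambda$ and $\sup_Bd_N(A^B)\le1/N$. Let $w$ be smooth and periodic, $f=\cL w$, and $B=B(x,r)$ with $r\le L$. Then
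\begin{align}
\|w-\av w_B\|_{5,B(x,Rr)}&\le CR^{1/4}\,\omega_f(x,r)&&(R\ge1),\label{eq:reg1}\\
\|w-\av w_{B(\cdot,s)}\|_{5,B}&\le C(s/r)^{1/15}\,\omega_f(x,r)&&(0<s\le r).\label{eq:reg2}
\end{align}
\end{thm}

These estimates show that if $\omega_f(x,r)$ is bounded along a sequence, then the rescaled functions $w(x+r\,\cdot)-\av w_B$ are precompact in $L^5_{loc}$, and their limits grow at most like $R^{1/4}$.

\medskip\noindent{\bf Proof.}
{\it Step 1.} Let
\[
M=\sup_{B=B(x,r)}\|w-\av w_B\|_{1,B}/\omega_f(x,r).
\]
To ensure that $M$ is finite, we replace $f$ by $|f|+\varepsilon$ in $\omega_f$, and let $\varepsilon\to0$ at the end. We claim that (\ref{eq:reg1}) and (\ref{eq:reg2}) hold with the constant $CM$.

By Young's inequality, for $t\le r$ the function $y\mapsto t\|f\|_{3/2,B(y,t)}$ has $\|\cdot\|_{5,B}$ norm at most $C(t/r)^{1/15}\omega_f(x,r)$. Inserting this in the definition of $\omega_f$, we get
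\[
\|\omega_f(\cdot,s)\|_{5,B}\le C(s/r)^{1/15}\omega_f(x,r).
\]
Telescoping gives $|w(y)-\av w_{B(y,s)}|\le CM\sum_{k\ge0}\omega_f(y,2^{-k}s)$, and (\ref{eq:reg2}) follows. The case $s=r$ yields (\ref{eq:reg1}) for $R=1$. For general $R$ we compare the means over the discs $B(x,2^kr)$ and use (\ref{eq:omega}). Radii beyond $L$ contribute nothing new, by periodicity.

\smallskip\noindent
{\it Step 2.} It remains to bound $M$. If the theorem is false, there are examples with $N\to\infty$ and $M\to\infty$. Choose a disc $B$ on which half of the supremum is reached, normalise $w$ so that $\av w_B=0$ and $M\omega_f(x,r)=1$, and rescale $B$ to the unit disc.

By Step 1, a subsequence converges in $L^5_{loc}$ to a non-constant function $w_\infty$ of growth $O(R^{1/4})$. By (\ref{eq:omega}), $rf(x+r\,\cdot)\to0$ in $L^{3/2}_{loc}$. By (\ref{eq:weight}), $\mu^B$ and $A^B$ are bounded in $L^{m/2}_{loc}$. A subsequence of $A^B$ converges weakly, and its limit $A_\infty$ lies in the compact set $\K$. Passing to the limit in $\dv(Aw)=\mu f$, we get $\dv(A_\infty w_\infty)=0$. This contradicts Lemma \ref{lem:K}. $\blacksquare$

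\medskip
We fix $N$ as in the theorem, and so large that $d_N(0)>2/N$.

\begin{lem}\label{lem:gap}
Under the hypotheses of Theorem \ref{th:reg}, the eigenspace of $E$ is $\Psi\mathbb H$, and the other eigenvalues of $H_L$ are at distance at least $c_1/L$ from $E$.
\end{lem}

\noindent{\bf Proof.}
If $\cL w=\lambda w$, then $\|w-\av w_{B_L}\|_{5,B_L}\le CL|\lambda|\,\|w\|_{5,B_L}$ by (\ref{eq:reg1}). For $\lambda=0$, $w$ is constant. Otherwise $\int_\T\mu w=0$, and (\ref{eq:weight}) gives $\|w\|_{5,B_L}\le C\|w-\av w_{B_L}\|_{5,B_L}$. $\blacksquare$

\medskip
Let $c_0=\min(c_1/3,\sqrt{1-\beta})$. We measure the quality of a potential by
\[
\F(q)=\min\Big\{1,\ \inf_{(\Psi,E)}\max\Big(\frac{\Lambda(\Psi)}\Lambda,\ N\sup_Bd_N(A^B),\ \frac{L|E|}{c_0}\Big)\Big\}.
\]
If $\F(q)<1$, then by Lemma \ref{lem:gap} there is exactly one corrector, up to a constant right factor, for which the maximum is less than $1$. We shall always use this one.

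An {\it observable} at $B$ is a smooth function of finitely many integrals $\int A^B_j\varphi$ and $\int\mu^B\varphi$, with Schwartz functions $\varphi$, which is unchanged when $\Psi$ is multiplied on the right by a constant.

\begin{lem}\label{lem:lip}
The function $\F$ is continuous on $C^\infty(\T)$, and
\[
|\F(q+h)-\F(q)|\le C\|h\|_{L^2(\T)} .
\]
On the set $\{\F<1\}$, the quantity $LE$ and each observable are bounded, and their derivatives in the direction $h$ are at most $C\|h\|_{L^2(\T)}$.
\end{lem}

\noindent{\bf Proof.}
Near a potential with $\F<1$, the corrector depends smoothly on $q$, by Lemma \ref{lem:gap}. Thus $\F$ is upper semicontinuous. If $q_n\to q$ and $\F(q_n)\le c<1$, a subsequence of the normalised correctors converges in $C^1$. The limit has no zeros, because $|\Psi|^{-m}$ is integrable. Thus $\F$ is also lower semicontinuous.

Let a dot denote the derivative in the direction $h$, and write $\dot\Psi=\Psi w$. Then
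\begin{equation}\label{eq:var}
\dot E=\frac{\int_\T\mu h}{\int_\T\mu},\qquad\cL w=\dot E-h,\qquad
\dot\mu=2\mu\re w,\qquad\dot A_j=\bar wA_j+A_jw .
\end{equation}
By (\ref{eq:weight}), $L|\dot E|\le C\|h\|_{L^2}$. Hence $\omega_{\cL w}\le C\|h\|_{L^2}$ on every disc. Adding a constant to $w$ only changes the right factor of $\Psi$, so for a given disc $B$ we may assume $\av w_B=0$. Now (\ref{eq:weight}) and (\ref{eq:reg1}) bound the derivatives of $\int A_j^B\varphi$ and $\int\mu^B\varphi$.

The derivative of $\log\|\Psi^{\pm1}\|_{m,B}$ is $\pm\av{|\Psi|^{\pm m}\re w}_B/\av{|\Psi|^{\pm m}}_B$. As $w$ has BMO norm at most $C\|h\|_{L^2}$, this is bounded by the John--Nirenberg and reverse H\"older inequalities. So $\F$ is locally Lipschitz on $\{\F<1\}$ with a uniform constant, and the global bound follows by continuity. $\blacksquare$

\section{The renormalised velocity}

We return to the random potential (\ref{eq:q}) on $\T$. The eigenvalues of $D$ on the unit torus are $\pm2\pi|k|$, $k\in\mathbb Z^2$.

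\begin{thm}\label{th:velocity}
Let $g\to0$, $L\ge10$ and $g^2\log L\to\pi\beta_0$, where $0\le\beta_0<1$. Then the eigenvalues of $LH_L$ converge in probability, with their multiplicities, to
\[
\pm2\pi\sqrt{1-\beta_0}\,|k|,\qquad k\in\mathbb Z^2 .
\]
\end{thm}

We shall derive this from the following description of the corrector, in which $v$ is the function (\ref{eq:v}).

\begin{thm}\label{th:hom}
Let $g\to0$, $L\ge10$ and $g^2\log L\le\pi\beta$. Then $\Prob(\F\ge1/2)\to0$. Let $B=B(0,r)$, where $1\le r\le L$ depends on $g$ in any way. For a suitable choice of the right factor of $\Psi$, we have, in probability,
\begin{equation}\label{eq:flat}
LE\to0,\qquad\mu^B\to1\ \mbox{ in } L^2_{loc},\qquad A_j^B-v(r)e_j\wto0 .
\end{equation}
\end{thm}

We use three standard facts on Gaussian measures \cite{Bo}. For a function $Y(q)$, let $|\nabla Y|$ be the supremum of its derivatives in the directions $h=u*k$ with $\|k\|_{L^2(\T)}\le1$. Note that $\|h\|_{L^2}\le\|k\|_{L^2}$. If $Y$ is Lipschitz in these directions, then
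\begin{align}
\Prob(|Y-\E Y|>s)&\le2\exp\big(-s^2/(2g^2\sup|\nabla Y|^2)\big),\label{eq:conc}\\
\|Y-\E Y\|_{L^4(\Prob)}&\le Cg\,\big\|\,|\nabla Y|\,\big\|_{L^4(\Prob)} .\label{eq:poinc}
\end{align}
If $\Prob(\mathcal T)\ge1/2$, Borell's isoperimetric inequality gives
\begin{equation}\label{eq:borell}
\Prob\big(q\notin\mathcal T+\{u*k:\|k\|_{L^2}\le\rho\}\big)\le e^{-\rho^2/2g^2}.
\end{equation}

The law of $q$ and the function $\F$ are invariant under translations, under rotation by $\pi/2$, and under $q\mapsto-q$. The rotation acts on $\mu$ as on a scalar and on $A$ as on a vector field. The change of sign replaces $(\Psi,E)$ by $(e_3\Psi,-E)$, and so $(\mu,A)$ by $(\mu,-A)$.

\medskip\noindent{\bf Proof of Theorem \ref{th:hom}.}
We pass to subsequences without comment. An asymptotic statement proved for every sequence of radii holds uniformly in the radius. In Steps 1--5 we make the additional assumption
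\begin{equation}\label{eq:boot}
\E\F\le1/4,
\end{equation}
which is removed in Step 6. By (\ref{eq:conc}), it implies $\Prob(\F\ge1/2)\le e^{-c/g^2}$.

Let $\vartheta$ be a Lipschitz function of $\F$ with values in $[0,1]$, equal to $1$ for $\F\le1/2$ and to $0$ for $\F\ge3/4$. By Lemma \ref{lem:lip}, $\vartheta Y$ is Lipschitz for every observable $Y$, so its fluctuations are $O(g)$. The derivative of $\vartheta$ is supported in an event of exponentially small probability and plays no part below. We normalise $\Psi$ so that $\mu$ has mean $1$ on $\T$. Then stationarity and (\ref{eq:weight}) give
\begin{equation}\label{eq:moment}
\E\,\vartheta\mu(0)^{m/2}\le C .
\end{equation}

\smallskip\noindent
{\it Step 1. The current is asymptotically constant on each scale.}
The variable $\vartheta LE$ is odd in $q$, so $LE\to0$. For a non-zero test function $\varphi\ge0$, the variable
\[
\vartheta\log\Big(\int\mu^B\varphi(\cdot-y)\Big/\int\mu^B\varphi\Big)
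\]
has mean zero by stationarity, so it tends to zero. Hence weak limits of $\mu^B$ are constant, and $\mu^B\wto1$.

The scalar products $\big(\int A_j^B\varphi\big)\cdot\big(\int A_k^B\varphi'\big)$ are observables, so they converge in probability to deterministic limits. These limits are invariant under rotation by $\pi/2$ and, since $\mu^B\wto1$, under translations. Let $A_\infty$ be a weak limit of $A^B$ along potentials which realise them. The symmetries then act by orthogonal maps on the span of the values of $A_\infty$, which has dimension at most $3$. The representation of the translations has at most three frequencies, and their set is invariant under rotation by $\pi/2$. So the only frequency is $0$, and $A_\infty$ is constant.

By rotation invariance, $A_{\infty,j}\cdot A_{\infty,k}=v^2\delta_{jk}$ with a deterministic $v$. Since $d_N(A_\infty)\le1/N$ and $d_N(0)>2/N$, we have $v\ge c$. After a choice of the right factor,
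\begin{equation}\label{eq:flat0}
\mu^B\wto1,\qquad A_j^B\wto ve_j .
\end{equation}

We add a deterministic observation. Suppose that $\F<1$ and that $r(q-E)\to0$ uniformly on each fixed multiple of a disc $B$ of radius $r$. By (\ref{eq:weight}), interior estimates for $D$ and the classical Liouville theorem,
\begin{equation}\label{eq:small}
\Psi^B\ \mbox{converges locally uniformly to a constant of modulus } 1 .
\end{equation}
This applies, in probability, to $B=B_1$.

\smallskip\noindent
{\it Step 2. Linear response.}
Let $r/L\to0$. Take potentials with $\F<1$ which satisfy (\ref{eq:flat0}), and arbitrary smooth directions $h$ with $\|h\|_{L^2}\le1$. Let $w$ be as in (\ref{eq:var}), with $\av w_B=0$. By Theorem \ref{th:reg}, $w(r\,\cdot)$ converges in $L^5_{loc}$ to a function $w_\infty$ of growth $O(R^{1/4})$. Also $r\dot E\to0$, and $r\mu^Bh(r\,\cdot)$ converges weakly in $L^{3/2}_{loc}$ to a real function $\tilde h$. The limit of $\cL w=\dot E-h$ is
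\[
vDw_\infty=-\tilde h .
\]
Hence $v\Delta w_\infty=D\tilde h$, which has no real part. So $\re w_\infty$ is harmonic, and therefore zero. By (\ref{eq:var}),
\begin{equation}\label{eq:resp}
\dot\mu^B\wto0,\qquad\curl\dot A^B\wto2v\im(e_3Dw_\infty)=-2\tilde h\,e_3 .
\end{equation}
As the directions were arbitrary, we can use (\ref{eq:resp}) to find the limit in probability of $|\nabla Y|$ for observables $Y$.

\smallskip\noindent
{\it Step 3. The density is asymptotically constant.}
Let $p_t$ be the kernel of $e^{t\Delta}$ and $Z=\int\mu^B\nabla p_1$. Rotation by $\pi$ shows that $\E\vartheta Z=0$. By (\ref{eq:poinc}), $\|\vartheta Z\|_{L^4(\Prob)}=O(g)$. If $r/L\to0$, then $|\nabla Z|\to0$ in probability by (\ref{eq:resp}), and the bound improves to $o(g)$. Stationarity and Parseval's identity give
\[
\E\,\vartheta^2\big(|p_1*\mu(0)|^2-|p_{L^2}*\mu(0)|^2\big)
=4\int_1^L\E\big[\vartheta^2\av\mu_{B_r}^2|Z|^2\big]\frac{dr}r .
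\]
By (\ref{eq:moment}) and $g^2\log L\le\pi$, the right hand side tends to zero. Poincar\'e's inequality on $\T$ and the bound on $Z$ at $r=L$ give $\E\,\vartheta^2|p_{L^2}*\mu(0)-1|^2=O(g^2)$. Hence $p_1*\mu(0)\to1$ in probability, and $\mu(0)\to1$ by (\ref{eq:small}).

By (\ref{eq:moment}) and stationarity, it follows for every $r$ that $\vartheta\av\mu_B\to1$ in $L^4(\Prob)$, and that $\mu^B\to1$ in $L^2_{loc}$ in probability. In particular, for potentials with this property, the function $\tilde h$ of Step 2 is simply the weak limit of $rh(r\,\cdot)$.

\smallskip\noindent
{\it Step 4. The value of $v$.}
Put
\[
a_j=\int p_1A_j^B\ \ (j=1,2),\quad a_3=a_1\times a_2,\quad X=\int p_1\curl A^B,\quad Y_j=X\cdot a_j .
\]
The $Y_j$ are observables. The variables $Y_1,Y_2$ are odd under rotation by $\pi$, and $Y_3$ is odd in $q$. So $\E\vartheta Y_j=0$ and $\|\vartheta Y_j\|_{L^4(\Prob)}=O(g)$.

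Suppose that $r\to\infty$ and $r/L\to0$, and consider the linear functional
\[
\ell(q)=-2v^2r\,(p_{r^2}*q)(0).
\]
By (\ref{eq:flat0}), $X\to0$, $a_j\to ve_j$ for $j=1,2$, and $a_3\to v^2e_3$. Hence, by (\ref{eq:resp}) and Step 3, the gradients of $Y_1$, $Y_2$ and $Y_3-\ell$ tend to zero in probability. By (\ref{eq:poinc}), the variables $\vartheta Y_1$, $\vartheta Y_2$ and $\vartheta Y_3-\ell$ are $o(g)$ in $L^4(\Prob)$.

For every $r$, the Gram matrix of $a_1,a_2,a_3$ converges to ${\rm diag}(v^2,v^2,v^4)$, and by (\ref{eq:conc}) a deviation of fixed size is exponentially unlikely. As $\|p_1\|^2_{L^2}=1/8\pi$, we obtain
\[
\E\big[\vartheta^2\av\mu_B^2|X|^2\big]=v^{-4}\,\E\ell^2+o(g^2)=\frac{g^2}{2\pi}+o(g^2)
\]
when $r\to\infty$ and $r/L\to0$, and the bound $O(g^2)$ in all cases.

Since $\dv A=0$, the functions $\nabla p_t*A$ and $p_t*\curl A$ have the same norm in $L^2(\T)$. Parseval's identity now gives, for any $1\le r\le L$,
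\[
\E\,\vartheta^2\big(|p_1*A(0)|^2-|p_{r^2}*A(0)|^2\big)
=4\int_1^r\E\big[\vartheta^2\av\mu_{B_s}^2|X|^2\big]\frac{ds}s=\frac{2g^2}\pi\log r+o(1),
\]
with $X$ taken at $B_s$. By (\ref{eq:moment}), (\ref{eq:flat0}), (\ref{eq:small}) and Step 3, the left hand side tends to $2-2v^2$. Thus $v=\lim v(r)$, and (\ref{eq:flat}) is proved.

\smallskip\noindent
{\it Step 5. All discs at once.}
Consider the net of discs $B=B(x,r)$, where $r\in[1,L]$ is a power of $2$ and $x\in r\mathbb Z^2\cap[0,L)^2$. For each of them choose a set $\mathcal T_B\subset\{\F<1\}$ of probability at least $1/2$, in such a way that (\ref{eq:flat}) holds along every sequence of potentials taken from these sets. For $r=1$ we also require $|q|\le1$ on $B(x,3)$. Put
\[
\rho_r^2=4g^2\log(L/r)+g .
\]
There are $O(L^2/r^2)$ discs of radius $r$ and $O(g^{-2})$ radii. So by (\ref{eq:borell}), outside an event of probability $O(g^{-2}e^{-1/2g})$, for each disc of the net we can write
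\begin{equation}\label{eq:split}
q=q'+h,\qquad q'\in\mathcal T_B,\qquad h=u*k,\qquad\|k\|_{L^2}\le\rho_r .
\end{equation}

Take a sequence of such potentials with $\F(q)<1$, and a sequence of discs of the net. Let $(\Psi',E')$ be the corrector of $q'$. Normalise $\Psi$ and $\Psi'$ on $B$ and put $w=\Psi'^{-1}\Psi$. Then
\[
\cL'w=(E-E'-h)w .
\]
By (\ref{eq:weight}), $\|w\|_{6,B(x,Rr)}\le CR^{4/m}$, so $\omega_{\cL'w}(x,r)\le C$. By Theorem \ref{th:reg} for $\Psi'$, the rescaled $w$ converges in $L^5_{loc}$ to a function $w_\infty$ of growth $O(R^{4/m})$. Let $v=\lim v(r)$, and let $\tilde h$ be the weak limit of $r(h+E'-E)(x+r\,\cdot)$. Using (\ref{eq:flat}) for $\Psi'$, we get
\begin{equation}\label{eq:lim}
(vD+\tilde h)w_\infty=0,\qquad A_j^B\wto v\,\bar w_\infty e_jw_\infty,\qquad|\Psi^B|\to|w_\infty|
\end{equation}
locally in measure. Also $\|w_\infty\|_{2,B_1}=1$.

Suppose first that $r/L\to0$, and let $b=\lim g^2\pi^{-1}\log r\in[0,\beta]$. Then $r(E-E')\to0$ and $v^2=1-b$, so
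\begin{equation}\label{eq:key}
\|\tilde h/v\|_{L^2}^2\le4\pi\,\frac{\beta-b}{1-b}\le4\pi\beta .
\end{equation}
By Theorem \ref{th:liouville}, ${\rm ess\,sup}\,|w_\infty|\le\Lambda_0\,{\rm ess\,inf}\,|w_\infty|$.

Suppose next that $r/L$ has a positive limit. Then $\rho_r\to0$, so $\tilde h$ is the constant $-\lim rE$, and $w_\infty$ is a periodic eigenfunction of $vD$. As $L|E|\le c_0<2\pi v$, we must have $LE\to0$, and $w_\infty$ is constant.

In both cases the limit of $A^B$ belongs to $\K$. By the reverse H\"older inequality, $|\Psi^B|^{\pm m}$ are locally uniformly integrable, so $\limsup\|\Psi\|_{m,B}\|\Psi^{-1}\|_{m,B}\le\Lambda_0$.

These two conclusions extend to any sequence of discs of radius at most $L$. If the radii are bounded below, we use (\ref{eq:lim}) for a neighbouring disc of the net of comparable size. If they tend to zero, then $q$ is bounded near the discs by (\ref{eq:split}) with $r=1$, and we use (\ref{eq:small}). The largest disc of the net gives $LE\to0$. Hence $\F(q)\le1/8+o(1)$ for the potentials considered, and
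\begin{equation}\label{eq:better}
\E\F\le1/8+o(1).
\end{equation}

\smallskip\noindent
{\it Step 6. Removal of (\ref{eq:boot}).}
For fixed $L$, the expectation $\E\F$ is continuous in $g$, and it equals $1/\Lambda\le1/8$ at $g=0$. If (\ref{eq:boot}) failed along a sequence, we could decrease each $g$ until $\E\F=1/4$. The new sequence would satisfy all our assumptions and contradict (\ref{eq:better}). $\blacksquare$

\begin{rem}
The velocity (\ref{eq:v}) stays positive, and the strongest fluctuation in the sample stays below the constant $4\pi$ in (\ref{eq:key}), under exactly the same condition $\beta<1$. This is why the argument reaches the critical scale, and why it needs the sharp constant in Lemma \ref{lem:bar}.
\end{rem}

\noindent{\bf Proof of Theorem \ref{th:velocity}.}
Choose $\beta\in(\beta_0,1)$, and take potentials with $\F<1$ which satisfy (\ref{eq:flat}) with $r=L$. Let $v=\sqrt{1-\beta_0}$ and rescale $\T$ to the unit torus. The operator $L(H_L-E)$ is unitarily equivalent to $\mu^{1/2}L\cL\mu^{-1/2}$. Let $G$ be the inverse of the latter, extended by zero on its kernel.

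Let $f_n\wto f$ in $L^2$, with $f_n$ smooth. By (\ref{eq:weight}), $\mu^{-1/2}f_n$ is bounded in $L^{3/2}$. By Theorem \ref{th:reg}, $\mu^{-1/2}Gf_n$ is precompact in $L^5$. By (\ref{eq:flat}), any limit $w$ has mean zero and satisfies $vDw=f-\av f$. Hence $Gf_n\to(vD)^{-1}(f-\av f)$ in $L^2$. Since the limit operator is compact, $G$ converges to it in norm. The theorem follows from this, Lemma \ref{lem:gap} and $LE\to0$. $\blacksquare$

\medskip
We shall also need approximate zero modes of compact support.

\begin{lem}\label{lem:quasi}
Let $L=e^{\pi\beta/g^2}$. With probability tending to $1$, there is $\phi\in C_0^\infty(B_{L/4})$ with $\|\phi\|=1$ and $\|H\phi\|\le C_0\sqrt{1-\beta}/L$, where $C_0$ is an absolute constant.
\end{lem}

\noindent{\bf Proof.}
Rescale to the unit torus and let $v=\sqrt{1-\beta}$. Fix a non-zero $w_0\in C_0^\infty(B_{1/8})$, and $\theta\in C_0^\infty(B_{1/4})$ with $\theta=1$ on $B_{1/8}$. Solve $L\cL w=vDw_0-c$, where the constant $c$ is the $\mu$-mean of $vDw_0$ and tends to zero. As in the preceding proof, $w\to w_0$ in $L^5$ after the addition of a constant. Hence $(D\theta)\Psi w\to0$ in $L^2$. For $\phi=\theta\Psi w$ we get $\|\phi\|\to\|w_0\|$ and $\|LH\phi\|\to v\|Dw_0\|$. $\blacksquare$

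\section{The density of states}

\begin{thm}\label{th:dos}
For every $\varepsilon>0$ there is $g_0>0$ such that
\[
e^{-(\pi+\varepsilon)/g^2}\,|I|\le\nu_g(I)\le e^{-(\pi-\varepsilon)/g^2}\,|I|
\]
for $0<g<g_0$ and every interval $I\subset[-e^{-\pi/g^2},e^{-\pi/g^2}]$.
\end{thm}

The first tool is a standard form of spectral averaging.

\begin{lem}\label{lem:av}
Let $H'$ be self-adjoint in $L^2$, let $0\le\chi\le1$, and put $P_t=1_I(H'+t\chi)$. If $a$ is supported in $\{\chi=1\}$, then
\[
\int_\R\|P_ta\|^2\,dt\le|I|\,\|a\|^2 .
\]
Equality holds if, in addition, $a\in{\rm Dom}(H')$ and $H'a$ is supported in $\{\chi=1\}$.
\end{lem}

\noindent{\bf Proof.}
Fix $z$ with $\im z>0$, and let $R_t=(H'-t\chi-z)^{-1}$. Then $F(t)=(a,R_ta)$ is a Herglotz function, continuous up to the real axis. Taking imaginary parts gives $\|\chi^{1/2}R_{is}\chi^{1/2}\|\le1/s$ for $s>0$. Hence
\[
\frac1\pi\int_\R\im F(t)\,dt=\lim_{s\to\infty}s\im F(is)\le\|a\|^2 .
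\]
Under the additional assumption, $-isF(is)=\|a\|^2-(a,R_{is}(H'-z)a)\to\|a\|^2$, so equality holds. The left hand side is the Poisson integral at $z$ of the measure $I\mapsto\int\|P_ta\|^2dt$, and the lemma follows. $\blacksquare$

\medskip
For $r\ge2$ let $\Theta_r(q)$ be the least constant such that
\[
|\psi(0)|^2\le\Theta_r^2\Big(r^{-2}\|\psi\|^2_{L^2(B_r)}+\|H\psi\|^2_{L^2(B_r)}+\|H^2\psi\|^2_{L^2(B_1)}\Big)
\]
for all smooth $\psi$. It depends only on the restriction of $q$ to $B_r$. It is finite, by the interior estimate
\begin{equation}\label{eq:int}
|\psi(0)|\le C(1+\|q\|_{C^1(B_1)})^2\sum_{k=0}^2\|H^k\psi\|_{L^2(B_1)} .
\end{equation}

\begin{lem}\label{lem:theta}
Let $L=e^{\pi\beta/g^2}$ and $T=L^{5/m}$. For small $g$,
\[
\Prob(\Theta_r>T)\le C(r/L)^2\qquad(2\le r\le L/4).
\]
\end{lem}

\noindent{\bf Proof.}
On the torus, the event that $\F<1$ and $\|q\|_{C^1(\T)}\le1/g$ has probability at least $1/2$, by Theorem \ref{th:hom} and a Gaussian tail bound. We claim that $\Theta_r\le T$ on this event.

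Let $\theta\in C_0^\infty(B_r)$ equal $1$ on $B_{r/2}$, with $|\nabla\theta|\le C/r$. Put
\[
w=\Psi^{-1}\theta\psi,\qquad J=r^{-1}\|\psi\|_{L^2(B_r)}+\|H\psi\|_{L^2(B_r)} .
\]
Then $\|(H-E)\theta\psi\|\le CJ$. On every disc of radius at least $1$ we have $\|\Psi^{\pm1}\|_{m,B}\le CL^{2/m}$, by (\ref{eq:weight}). So $\omega_{\cL w}(0,s)\le CL^{2/m}J$ for $s\ge1$. As $w$ vanishes on half of the torus, summing (\ref{eq:reg1}) over dyadic radii gives $\|w\|_{5,B_1}\le CL^{2/m}J\log L$. Hence $\|\psi\|_{L^2(B_1)}\le CL^{4/m}J\log L$, and (\ref{eq:int}) proves the claim.

The event is translation invariant, so the claim holds around every point of $\T$. The torus contains $n\ge c(L/r)^2$ disjoint discs of radius $r+1$. The restrictions of $q$ to the concentric discs of radius $r$ are independent, and have the same law as in the plane. Thus $(1-\Prob(\Theta_r>T))^n\ge1/2$. $\blacksquare$

\medskip\noindent{\bf Proof of Theorem \ref{th:dos}.}
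Let $L=e^{\pi\beta/g^2}$ and $P=1_I(H)$. For a radius $r\ge2$ put $\chi=u*1_{B_{r+1}}$, so that $0\le\chi\le1$ and $\chi=1$ on $B_r$. Splitting off the mean of the white noise over $B_{r+1}$, we write
\[
q=q'+t\chi,\qquad H'=D+q',
\]
where $t$ is a centred Gaussian variable of variance $g^2/|B_{r+1}|$, independent of $q'$. We denote integration in $t$ by $\E_t$.

\smallskip\noindent
{\it Step 1. The lower bound.}
Take $r=L/4$ and $\delta=2C_0\sqrt{1-\beta}/L$, so that $I\subset[-\delta,\delta]$ for small $g$. Since $Lt\to0$ in probability, Lemma \ref{lem:quasi} shows that, for a set of $q'$ of probability at least $1/2$, there is $\phi\in C_0^\infty(B_r)$ with $\|\phi\|=1$ and $\|H'\phi\|\le\delta$. From $t\phi=H\phi-H'\phi$ we get
\[
(|t|-\delta)\|P\phi\|\le\|PH'\phi\| .
\]
Both parts of Lemma \ref{lem:av} now give
\[
\int_{|t|\le3\delta}\|P\phi\|^2dt\ge|I|-\frac{|I|\,\|H'\phi\|^2}{4\delta^2}\ge\frac34|I| .
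\]
For $|t|\le3\delta$ the density of $t$ is at least $cL\exp(-C_1(1-\beta)/g^2)$, with an absolute constant $C_1$. Also $\|P\phi\|^2\le\tr(1_{B_r}P1_{B_r})$, and the latter has expectation $|B_r|\,\nu_g(I)$. Therefore
\[
\nu_g(I)\ge c\,|I|\exp\Big(-\frac{\pi\beta+C_1(1-\beta)}{g^2}\Big).
\]
We choose $\beta$ close to $1$.

\smallskip\noindent
{\it Step 2. An upper bound on a single scale.}
Let $2\le r\le L/4$, so that $I\subset[-1/r,1/r]$. By the definition of $\Theta_r(q')$ and the Riesz representation theorem, each component of $\psi(0)$ can be written as
\[
(a_0,\psi)+(a_1,H'\psi)+(a_2,H'^2\psi).
\]
Here the $a_k$ are supported in $B_r$, do not depend on $t$, and satisfy $r\|a_0\|,\|a_1\|,\|a_2\|\le\Theta_r(q')$. On $B_r$ we have $H'=H-t$. Applying this to $\psi$ in the range of $P$, we see that $\tr P(0,0)$ is bounded by a sum of terms $C(|t|+1/r)^{2k}\|Pa_k\|^2$. By Lemma \ref{lem:av}, for any function $Y(t)\ge0$,
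\begin{equation}\label{eq:one}
\E_t\big[Y\tr P(0,0)\big]\le\frac{C|I|}{gr}\,\Theta_r(q')^2\,\sup_t\Big\{Y(t)(1+r|t|)^4e^{-r^2t^2/g^2}\Big\}.
\end{equation}
Directly from the definition we also have, for $s=r$ and $s=2r$,
\begin{equation}\label{eq:robust}
C^{-1}(1+r|t|)^{-2}\le\Theta_s(q)/\Theta_s(q')\le C(1+r|t|)^2 .
\end{equation}

\smallskip\noindent
{\it Step 3. Summation over the scales.}
Let $r$ run through the powers of $2$ from $2$ to $r_*$, the largest one not exceeding $L/4$. The events
\[
\mathcal E_1=\{\Theta_2>T^2\},\quad
\mathcal E_r=\{\Theta_r\le T^2<\Theta_{2r}\}\ \ (r<r_*),\quad
\mathcal E_{r_*}=\{\Theta_{r_*}\le T^2\}
\]
cover the probability space. We apply (\ref{eq:one}) on the scale $r$, with $Y$ the indicator of $\mathcal E_r$. By (\ref{eq:robust}), $\Theta_r(q')\le CT^2(1+r|t|)^2$ on this event. So $\mathcal E_{r_*}$ contributes at most $CT^4|I|/(gL)$ to $\nu_g(I)$.

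Let $r<r_*$. The values $r|t|>1/g$ contribute at most $CT^4|I|g^{-1}e^{-1/2g^4}$. Suppose that $q'+t\chi\in\mathcal E_r$ for some $t$ with $r|t|\le1/g$. As $T$ is exponentially large, (\ref{eq:robust}) shows that $\Theta_{2r}(q'+t'\chi)>T$ whenever $r|t'|\le1$. By Lemma \ref{lem:theta}, the set of such $q'$ has probability at most $2\,\Prob(\Theta_{2r}>T)\le C(r/L)^2$. Hence $\mathcal E_r$ contributes at most $CT^4|I|\,r/(gL^2)$.

On $\mathcal E_1$ we use (\ref{eq:one}) with $r=2$. By (\ref{eq:int}), this event requires $\|q'\|_{C^1(B_1)}+|t|\ge cT$, so by Gaussian tail bounds it contributes less than $|I|e^{-1/g^4}$. Altogether,
\[
\nu_g(I)\le Cg^{-1}T^4L^{-1}|I|=Cg^{-1}|I|\exp\Big(-\frac{\pi\beta(1-20/m)}{g^2}\Big).
\]
We choose $\beta$ close to $1$ and $m$ large. $\blacksquare$

\begin{rem}
Theorem \ref{th:dos} determines the exponent, but not the prefactor. Our method says nothing about the spectral type of $H$, or about transport on scales beyond $e^{\pi/g^2}$, where the motion is expected to become diffusive.
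\end{rem}

\end{document}
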